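\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{Theorem}{Theorem}
\renewcommand{\theTheorem}{\Alph{Theorem}}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbf A}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bR}{\mathbf R}
\newcommand{\bT}{\mathbf T}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bx}{\mathbf x}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\Sha}{\mathrm{III}}
\newcommand{\alt}{\mathrm{alt}}
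\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\rec}{rec}

\begin{document}
\title[Realisable classes with bounded or wild ramification]{Realisable Galois module classes with bounded or wild ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a number field and $G$ a finite soluble group. We prove that each realisable class in $\Cl(O_FG)$ comes from a tame $G$-extension of $F$ in which the number of ramified primes is bounded in terms of $G$ alone. For supersoluble $G$, one prime for each non-trivial $F$-conjugacy class is enough, and this is best possible. The realisable classes form a group, with no hypothesis on $F$ or $|G|$, and both results carry over to extensions with prescribed wild ramification. For an arbitrary finite group we determine the subgroup that the realisable classes generate.
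\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a number field and $G$ a non-trivial finite group. A continuous homomorphism $\pi$ from the absolute Galois group of $F$ to $G$ defines a Galois $G$-algebra $F_\pi$, with ring of integers $O_\pi$. When $\pi$ is tame, $O_\pi$ is locally free over $O_FG$ and has a class $(O_\pi)\in\Cl(O_FG)$. Such classes are called \emph{realisable}, and they form a set $\cR(O_FG)$.

McCulloh \cite{Mc} proved that $\cR(O_FG)$ is a group when $G$ is abelian, and he conjectured that it is always a group. Particular non-abelian groups are treated in \cite{BGS}, \cite{BS} and the papers cited there. The most general published result is due to Agboola and McCulloh \cite[Theorem E]{AM}. They assume that $|G|$ is odd and prime to both the class number $h_F$ and the number of roots of unity in $F$. They conclude that $\cR(O_FG)$ is a group, each of whose elements is realised by infinitely many fields unramified at any given finite set of places.

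Apart from its hypotheses, this theorem leaves two questions open: how much ramification is needed to realise a class, and what happens when the ramification is wild. To discuss the first, call two elements of $G$ \emph{$F$-conjugate} if one is conjugate to the $a$-th power of the other, where $a$ is a value of the cyclotomic character of $F$. Let $k_F(G)$ be the number of non-trivial $F$-conjugacy classes. For abelian $G$, McCulloh's method needs only one ramified prime for each of these classes, and \cite[Conjecture B]{AM} would give the same for every $G$. The proof of \cite[Theorem E]{AM}, however, introduces auxiliary primes, and the step designed to remove them has been withdrawn \cite{AMc}.

Write $\nu(G)$ for the number of non-cyclic factors in a chief series of $G$. Then $\nu(G)\le\min(k_F(G),\log_4|G|)$, and $\nu(G)=0$ precisely when $G$ is supersoluble. Our main result is the following (see Section \ref{S:sol}).

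\begin{Theorem}\label{T:A}
Let $F$ be any number field and let $G$ be soluble. Then the realisable classes form a subgroup of $\Cl(O_FG)$. Each of them is realised by infinitely many tame field extensions $F_\pi/F$ in which at most
\[
k_F(G)+15\,\nu(G)
\]
places of $F$ ramify. These places can be taken outside any given finite set.
\end{Theorem}

The bound does not involve the degree, the units or the class group of $F$. Its first term is unavoidable (see Section \ref{S:arb}):

\begin{Proposition}\label{P:B}
Let $G$ be any finite group, and suppose that $h_F$ is divisible by a prime $l$ that is sufficiently large in terms of $G$. Then the group generated by $\cR(O_FG)$ contains a class $c$ such that every tame $\pi$ with $(O_\pi)=c$ is surjective and is ramified at no fewer than $k_\bQ(G)$ primes.
\end{Proposition}

A cyclic extension $F/\bQ$ of degree $l>|G|$ ramified at two primes has $l\mid h_F$ and $k_F(G)=k_\bQ(G)$. So for every supersoluble group there are fields over which the bound of Theorem \ref{T:A} is attained. For every soluble group, the bound is within $15\log_4|G|$ of the truth over these fields.

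In a wild extension $O_\pi$ is no longer locally free, but it can be compared with other rings of integers having the same completions at the wild places. For a finite set $S$ of places, let $\cR_S(O_FG)$ be the set of classes realised by tame extensions that split completely at $S$.

\begin{Theorem}\label{T:C}
Let $G$ be soluble, let $F_{\pi_0}$ be any Galois $G$-algebra over $F$, and let $S$ be a finite set of places containing those at which $\pi_0$ is wild. Then $\cR_S(O_FG)$ is a group. Consider the algebras $F_\pi$ that are locally isomorphic to $F_{\pi_0}$ at $S$ and tame elsewhere.

(a) For each of them there is a locally free module $P$ of rank one with $(P)\in\cR_S(O_FG)$ and
\[
O_\pi\oplus O_FG\simeq O_{\pi_0}\oplus P.
\]

(b) Every such $P$ arises in this way from infinitely many fields $F_\pi$ that are ramified at no more than $k_F(G)+15\nu(G)$ places outside $S$.
\end{Theorem}

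The same proof gives the analogue of Theorem \ref{T:A} for the square root of the inverse different, which is anticipated in the Introduction of \cite{AM} (see Remark \ref{R:sqrt}).

We do not prove McCulloh's conjecture for insoluble groups. By Proposition \ref{P:B}, doing so would solve the inverse Galois problem for $G$ over all the fields occurring there. Nor do we know whether the term $15\nu(G)$ can be removed. We can, however, identify the group generated by the realisable classes in all cases. An explicit description of it is given in Theorem \ref{T:gen}.

\begin{Theorem}\label{T:D}
For every number field $F$ and every finite group $G$, the group generated by $\cR(O_FG)$ is $\sum_H\Ind_H^G\cR(O_FH)$, where $H$ runs over the Sylow subgroups and the metacyclic subgroups of $G$.
\end{Theorem}

Bounds for the number of ramified primes, with no condition on $O_\pi$, have been given over $\bQ$ for $p$-groups of odd order \cite{Se}, for groups of odd order \cite{Ra}, and for $2$-groups \cite{Sc}. Soluble extensions with prescribed completions at finitely many places have been constructed, in increasing generality, by Neukirch \cite{Ne}, Harpaz and Wittenberg \cite{HW}, and Demeio \cite{De}. Such approximation theorems do not suffice here, because every ramified prime contributes to $(O_\pi)$.

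We now indicate how the proof goes. The Stickelberger factorisation of resolvends expresses any character of $\Cl(O_FG)$, evaluated at $(O_\pi)$, as a sum of local terms. These terms have the same shape as the local invariants of Brauer classes. Treating the two together reduces our problem to that of finding an extension with prescribed behaviour at $k_F(G)$ new primes, whose other new ramified primes split in a given field. We construct this extension along a chief series of $G$. At each stage we arrange for the vanishing of an obstruction that controls all the later stages. A cyclic chief factor needs no auxiliary primes, and a non-cyclic one needs five sets of three.

Several of the ideas are borrowed. The construction of three primes in Section \ref{S:coc} refines a device of Shafarevich (see \cite[Chapter IX]{NSW}). The groups $\cB_N$ are analogues of the horizontal Brauer groups of \cite{De}, and the use of a third difference on a grid, together with a combinatorial principle of Smith \cite{Sm}, is taken from that paper. Our obstruction is an arithmetic Chern--Simons invariant in the sense of \cite{Ki}, and our residues are a group-theoretic form of those in \cite{LS}. We prove what we need of all of these.

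Sections \ref{S:res} and \ref{S:coc} contain the cohomological tools. The existence theorem for soluble extensions is stated in Section \ref{S:part} and proved in Sections \ref{S:part}--\ref{S:noncyc}. Section \ref{S:loc} computes the local terms. Theorems \ref{T:A} and \ref{T:C} are proved in Section \ref{S:sol}, and Theorem \ref{T:D} and Proposition \ref{P:B} in Section \ref{S:arb}.

\medskip
\noindent\textbf{Notation and conventions.}
We write $\Omega=\Gal(F^c/F)$, $\Omega_L=\Gal(F^c/L)$, and $\kappa$ for the cyclotomic character. We fix compatible primitive roots of unity $\zeta_e\in F^c$. For a place $v$, $\Omega_v$ is a decomposition group, and $\rec_v$ is the reciprocity map, sending uniformisers to Frobenius elements. For finite $v$, $\phi_v$ is a Frobenius lift, and $\sigma_v$ is the generator of tame inertia that multiplies $e$-th roots of uniformisers by $\zeta_e$. When a place is supplied by Chebotarev's theorem, we choose $\Omega_v$ along with it, so that $\phi_v$ is close to a prescribed element of $\Omega$.

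Let $n$ be an even multiple of $|G|$, and let $\mu$ be the group of roots of unity of order dividing a power of $n$. We write $\mu$ additively and identify $\zeta_e$ with $1/e\in\bQ/\bZ$. Put $A^\vee=\Hom(A,\mu)$. Cochains are continuous and normalised. Coefficients that are not shown are in $\mu$, and inflation maps are omitted from the notation.

The letter $T$ denotes a finite set of places containing those that divide $n\infty$, and $\Omega_T$ is the Galois group of the maximal extension of $F$ unramified outside $T$. We use local duality and Poitou--Tate duality \cite[Chapters VII, VIII]{NSW}. In particular $H^3(\Omega_T)=H^3(\Omega)=0$, since these groups are sums of the groups $H^3(\Omega_v)=\mu/2\mu=0$ over the real places.

\section{Residues and relative cohomology}\label{S:res}

In this section $\Pi$ and $\Gamma$ are profinite groups acting on $\mu$ through a character, again denoted by $\kappa$, and all homomorphisms respect this action. The finite kernels and the elements of finite order that we consider have order dividing a power of $n$.

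\begin{definition}
Let $\Pi\to\Gamma$ be a surjection with finite kernel $N$. A \emph{pair} $(\omega,\beta)$ consists of a $3$-cocycle $\omega$ on $\Gamma$ and a $2$-cochain $\beta$ on $\Pi$ with $d\beta=\omega$. We write $\cB(\Pi,\Gamma)$ for the group of pairs modulo those of the form $(d\eta,\eta+d\theta)$, with $\eta$ a cochain on $\Gamma$ and $\theta$ a cochain on $\Pi$. \qed
\end{definition}

If $x$ is an element with $\kappa(x)=1$, we define cochains on its centraliser by
\begin{align*}
(\beta/x)(w)&=\beta(w,x)-\beta(x,w),\\
(\omega/x)(w,w')&=\omega(x,w,w')-\omega(w,x,w')+\omega(w,w',x).
\end{align*}
Then $d(\beta/x)=(d\beta)/x$. When $\beta$ is a cocycle and $\kappa(w)=1$, the value $(\beta/x)(w)$ is the commutator of lifts of $w$ and $x$ to the extension defined by $\beta$. As $\mu$ is divisible, these commutators identify $H^2(A)$ with the group of alternating forms on $A$ when $A$ is finite abelian. On a semidirect product $A\rtimes\Gamma$ we write $\bx$ for the $1$-cocycle $(a,w)\mapsto a$.

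\begin{lemma}\label{L:pair}
(a) There is a natural exact sequence
\[
0\to H^1(\Gamma,N^\vee)\to\cB(\Pi,\Gamma)\to H^2(N)^\Gamma\to H^2(\Gamma,N^\vee).
\]

(b) If $\Pi=N\rtimes\Gamma$, then $(\omega,\beta)\mapsto\beta-\beta|_\Gamma$ identifies $\cB(\Pi,\Gamma)$ with the kernel of $H^2(\Pi)\to H^2(\Gamma)$. If also $N$ is abelian, the first map in (a) is $c\mapsto\pm c\cup\bx$.

(c) Let $N$ be abelian, and let $(\omega,\beta)$ come from $c\in H^1(\Gamma,N^\vee)$. If $w\in\Pi$ acts trivially on $N$ and $\mu$, then $c(w)(x)=\pm(\beta/x)(w)$ for $x\in N$. If $f:\Omega_v\to\Pi$ is a homomorphism and $y\in Z^1(\Omega_v,N)$, then $(yf)^*\beta-f^*\beta$ is a cocycle with class $\pm f^*c\cup y$.
\end{lemma}

\begin{proof}
The mapping cone of inflation from $\Gamma$ to $\Pi$ is computed by the Hochschild--Serre spectral sequence with its bottom row removed, and (a) is the resulting sequence of terms of low degree. Part (b) is the usual description of that spectral sequence for a split extension. Part (c) follows from (b) by pulling back to $N\times\widehat\bZ$ and to $N\rtimes\Omega_v$.
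\end{proof}

\begin{definition}
Let $s\in\Pi$ have finite order $e$ and satisfy $\kappa(s)=1$. Put
\[
W_s=\{w\in\Pi: wsw^{-1}=s^{\kappa(w)}\}.
\]
Let $\beta$ be a $2$-cochain such that $d\beta$ is inflated from a quotient of $\Pi$ in which $s$ is trivial; for example, $\beta$ may be a cocycle. Pulling back along $(\zeta_e^i,w)\mapsto s^iw$ gives a pair for $\mu_e\rtimes W_s\to W_s$. Since $H^2(\mu_e)=0$, Lemma \ref{L:pair} turns this into a character
\[
\partial_s\beta:W_s\to\tfrac1e\bZ/\bZ,
\]
the \emph{residue} of $\beta$ at $s$. We fix its sign so that $\partial_s\beta=\beta/s$ on $W_s\cap\Ker(\kappa)$. We have $\partial_{s^a}\beta=a\,\partial_s\beta$ for $a$ prime to $e$. \qed
\end{definition}

\begin{lemma}\label{L:local}
With a suitable choice of sign for the invariant maps, the following hold.

(a) Let $f_0:\Omega_v\to W_s$ be a homomorphism. Let $f$ be its twist by the Kummer cocycle of $u\in F_v^\times$, with $\mu_e$ identified with $\langle s\rangle$. Then
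\[
\inv_v(f^*\beta-f_0^*\beta)=\partial_s\beta(f_0(\rec_v u)).
\]

(b) Let $b$ be a $2$-cocycle on $\Pi$, let $w\in W_s$, and let $\overline\Pi$ be a sufficiently large finite quotient of $\Pi$. Let $v\nmid n\infty$ and $f:\Omega_v\to\Pi$. If $f$ is unramified in $\overline\Pi$, then $\inv_vf^*b=0$. If, in $\overline\Pi$, the map $f$ is tame with $f(\sigma_v)=s$ and $f(\phi_v)=w$, then $\inv_vf^*b=\partial_sb(w)$.
\end{lemma}

\begin{proof}
Part (a) is Lemma \ref{L:pair}(c), combined with the description of $\rec_v$ by cup products. The first claim in (b) holds because $\widehat\bZ$ has cohomological dimension one. For the second, replace $\Pi$ by its image in the product of $\kappa(\Pi)$ and a fixed finite quotient through which $b$ factors and in which $s$ has order $e$. Choose a uniformiser that has an $e$-th root fixed by $\phi_v$. Then $f$ is the twist of an unramified map by the Kummer cocycle of this uniformiser. Now use (a) and the continuity of $\partial_sb$.
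\end{proof}

We shall apply part (b) to finitely many cocycles at a time. Whenever such cocycles have been chosen, we enlarge $T$ so that they are unramified outside $T$, and we take all later Frobenius approximations close enough for (b) to apply.

\begin{lemma}\label{L:split}
Let $N$ and $N^*$ be closed normal subgroups of $\Pi$ that act trivially on $\mu$ and have trivial intersection. Let $b$ be a $2$-cocycle with $(b/x)(w)=0$ for all $x\in N$ and $w\in N^*$. Then $b$ is cohomologous to $\beta-\alpha$, where $\beta$ and $\alpha$ are cochains on $\Pi/N^*$ and $\Pi/N$, and $d\beta=d\alpha$ is inflated from $\Pi/NN^*$.
\end{lemma}

\begin{proof}
In the extension of $\Pi$ defined by $b$, the preimages $\tilde N$ and $\tilde N^*$ commute. Choose continuous normalised liftings $x\mapsto\tilde x$, $w\mapsto\tilde w$ and $g\mapsto\tilde g$ of $N$, $N^*$ and $\Pi/NN^*$ to this extension. Write $\tilde g\tilde h=x_{g,h}w_{g,h}\widetilde{gh}$, with continuous normalised functions $x_{g,h}\in\tilde N$ and $w_{g,h}\in\tilde N^*$. The products $\tilde x\tilde w\tilde g$ form a section over $\Pi$, and
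\[
\tilde x\tilde w\tilde g\cdot\tilde x'\tilde w'\tilde h
=(\tilde x\cdot\tilde g\tilde x'\tilde g^{-1}\cdot x_{g,h})\,(\tilde w\cdot\tilde g\tilde w'\tilde g^{-1}\cdot w_{g,h})\,\widetilde{gh}.
\]
The two brackets contribute the required cochains $\beta$ and $-\alpha$ to the factor set. The cocycle $d\beta=d\alpha$ factors through both quotients, and so through $\Pi/NN^*$.
\end{proof}

\section{Cocycles with prescribed local behaviour}\label{S:coc}

Let $A$ be a finite $\Omega$-module that is killed by a power of $n$ and unramified outside $T$. Put $\Pi=A\rtimes\Omega$. We identify $A$-valued $1$-cocycles with the corresponding sections of $\Pi$.

\begin{lemma}\label{L:one}
Let $s\in A$ and $w\in W_s$, and let $y_v\in Z^1(\Omega_v,A)$ for $v\in T$. Suppose that
\begin{equation}\label{E:one}
\sum_{v\in T}\inv_v(c\cup y_v)+\partial_s(c\cup\bx)(w)=0
\end{equation}
for all $c\in H^1(\Omega_T,A^\vee)$. If $u\notin T$ is a place with $\phi_u$ close enough to the image of $w$ in $\Omega$, then there is a cocycle $z\in Z^1(\Omega_{T\cup\{u\}},A)$ that is cohomologous to $y_v$ at each $v\in T$ and has $z(\sigma_u)=s$.
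\end{lemma}

\begin{proof}
Let $y_u$ be the tame cocycle that sends $\sigma_u$ to $s$ and $\phi_u$ to the $A$-component of $w$. By Lemma \ref{L:local}(b), the family $(y_v)_{v\in T\cup\{u\}}$ is orthogonal to the finite group $H^1(\Omega_T,A^\vee)$. This group consists of the classes in $H^1(\Omega_{T\cup\{u\}},A^\vee)$ that are orthogonal to the unramified classes at $u$. By the Poitou--Tate sequence, the family becomes global after we add an unramified class to $y_u$.
\end{proof}

This lemma gives no control over $z(\phi_u)$. We shall gain such control by using three places. Call $A$ \emph{admissible} if every $\Omega$-equivariant alternating form $A\times A\to\mu$ is the commutator form of a class in $H^2(\Pi)$.

\begin{lemma}\label{L:adm}
(a) If $\Delta$ is a finite quotient of $\Omega$, then $(\bZ/M)[\Delta]$ is admissible.

(b) Let $B$ be a simple $\Omega$-module on which $\Omega$ acts with soluble image $D$, and suppose that $\Omega\to D\times\kappa(\Omega)$ is surjective. Then $B$ is admissible, and $\Sha^2(F,B)=\Sha^2(F,B^\vee)=0$.
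\end{lemma}

\begin{proof}
(a) Given a form $h$, consider the central extension of $(\bZ/M)[\Delta]$ by $\mu$ with generators $X_\delta$ of order $M$ and commutators $[X_\delta,X_{\delta'}]=h(\delta,\delta')$. The group $\Omega$ acts on it by permuting the $X_\delta$, and the semidirect product gives the required class.

(b) Suppose that a non-trivial finite soluble group acts faithfully on a finite simple module. Any minimal normal subgroup then has order prime to that of the module and fixes no non-zero vector, so all cohomology groups vanish. By Chebotarev's theorem, $\Sha^1$ of a module is inflated from the image of $\Omega$ in its automorphism group. Hence $\Sha^1$ vanishes for $B$ and $B^\vee$, and so does $\Sha^2$ by duality. If $D=1$, then $B$ is cyclic and has no non-zero alternating form. Otherwise the same argument gives $H^2(D\times\kappa(\Omega),B^\vee)=0$, and admissibility follows from Lemma \ref{L:pair}.
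\end{proof}

\begin{proposition}\label{P:three}
Let $A$ be admissible and generated as a module by $s$. Let $w=(a_0,\phi)\in\Pi$, where $\phi$ acts trivially on $A$ and $\mu$. Suppose given $y_v\in Z^1(\Omega_v,A)$ for all $v$, unramified outside $T$, such that
\begin{equation}\label{E:three}
\sum_v\inv_vy_v^*b+\partial_sb(w)=0\qquad\text{for all }b\in H^2(\Pi).
\end{equation}
Then there are places $v_1,v_2,v_3\notin T$, with Frobenius lifts $\phi_{v_i}$ arbitrarily close to $\phi$, and a cocycle $z\in Z^1(\Omega,A)$ such that:

(i) $z$ is cohomologous to $y_v$ at each $v\in T$, and is unramified outside $T\cup\{v_1,v_2,v_3\}$;

(ii) $z(\sigma_{v_1})=z(\sigma_{v_2})=s$, $z(\sigma_{v_3})=-s$, and $z(\phi_{v_i})=a_0$ for each $i$.
\end{proposition}

\begin{proof}
Let $M$ be the exponent of $A$. Choose finitely many cocycles $b$ that realise all the equivariant alternating forms. Choose a finite Galois extension $L/F$ that splits $A$ and $\mu_M$ and is large enough for the desired approximation, and for Lemma \ref{L:local}(b) to apply to these cocycles. We may enlarge $T$ so that $L/F$ is unramified outside $T$.

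Put $R=(\bZ/M)[\Gal(L/F)]$, with the anti-involution $\delta^*=\kappa(\delta)\delta^{-1}$. Every equivariant bilinear form $h:A\times A\to\mu$ satisfies $h(x,rx')=h(r^*x,x')$. At a place $v\notin T$ where $\phi_v$ agrees with $\phi$ on $L$, Lemma \ref{L:local} gives
\begin{equation}\label{E:cup}
\inv_v(z\cup_hz')=h(z(\phi_v),z'(\sigma_v))-h(z(\sigma_v),z'(\phi_v))
\end{equation}
whenever one of $z$ and $z'$ is unramified.

We construct a sequence of distinct places $v_j\notin T$, with Frobenius lifts $\phi_j$ that agree with $\phi$ on $L$, and of cocycles $z_j$ on $\Omega_{T\cup\{v_j\}}$ that are cohomologous to $y_v$ on $T$ and have $z_j(\sigma_{v_j})=s$. We claim that at the $j$-th stage we may also impose
\begin{equation}\label{E:link}
z_j(\phi_i)=a_0+r_{ij}s,\qquad z_i(\phi_j)=a_0+r_{ij}^*s\qquad(i<j)
\end{equation}
for any given elements $r_{ij}\in R$.

Let $L_j/L$ be the extension cut out by $z_1,\dots,z_{j-1}$. Inertia at the $v_i$ shows that $\Gal(L_j/L)=A^{j-1}$. So there is $\phi'\in\Omega$ that agrees with $\phi$ on $L$ and has $z_i(\phi')=a_0+r_{ij}^*s$. We wish to apply Lemma \ref{L:one} to $\phi'$ and $T\cup\{v_1,\dots,v_{j-1}\}$, with the unramified conditions at the $v_i$ given by \eqref{E:link}.

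By inflation--restriction, $H^1(L_j/F,A^\vee)$ is generated by $H^1(L/F,A^\vee)$ and the classes $h(z_i,-)$. For classes of the first kind, \eqref{E:one} follows from \eqref{E:three}. For $h(z_i,-)$, the left-hand side of \eqref{E:one} is
\[
\sum_{v\in T}\inv_v(y_v\cup_hy_v)-h(s,a_0+r_{ij}s)+h(a_0+r_{ij}^*s,s),
\]
by \eqref{E:cup}. The terms involving $r_{ij}$ cancel, and what remains is \eqref{E:three} for $b=\bx\cup_h\bx$. Thus the left-hand side of \eqref{E:one} is a character that kills $H^1(L_j/F,A^\vee)$. Since $s$ generates $A$, this subgroup is the common kernel of the characters $c\mapsto c(w')(s)$ with $w'\in\Omega_{L_j}$. Multiplying $\phi'$ by a suitable $w'$ therefore gives \eqref{E:one} for all $c$. This proves the claim.

Put $e_j=z_j(\phi_j)-a_0$. Comparing \eqref{E:three} with the reciprocity law for $z_j^*b$ shows that $h(s,e_j)=0$ for every equivariant alternating form $h$. We deduce that
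\begin{equation}\label{E:sym}
e_j\in\bZ s+\{(r+r^*)s:r\in R\}.
\end{equation}
Indeed, suppose that $\chi\in A^\vee$ kills the group on the right, and set $h(r_1s,r_2s)=\chi(r_1^*r_2s)$. This expression is antisymmetric in $r_1$ and $r_2$, so it defines an equivariant form on $A$. The form is alternating because $h(s,s)=0$ and $s$ generates $A$. Hence $\chi(e_j)=h(s,e_j)=0$, which proves \eqref{E:sym}.

Multiplying $\phi_j$ by a power of $\sigma_{v_j}$ changes $e_j$ by an arbitrary multiple of $s$ and does not affect \eqref{E:link}. So we may assume that each $e_j$ has the form $(r+r^*)s$. Fix one such $r$ for each possible value of $e_j$.

We now specify the $r_{ij}$, for each of these values separately. If the value has occurred just once before the $j$-th stage, at the index $i$, we take $r_{ij}=-r^*$. If it has occurred twice, at $i<i'$, we take $r_{ij}=r$ and $r_{i'j}=r^*$. We stop when some value $e$ has occurred three times, and we renumber its indices as $1,2,3$. Then $r_{12}=-r^*$, $r_{13}=r$ and $r_{23}=r^*$. For $z=z_1+z_2-z_3$, the three elements $z(\phi_i)-a_0$ are
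\[
e-r^*s-rs,\qquad -rs+e-r^*s,\qquad r^*s+rs-e.
\]
All of them are zero, and so $z$ has the required properties.
\end{proof}

\section{Partial solutions and obstructions}\label{S:part}

In Sections \ref{S:part}--\ref{S:noncyc} the group $G$ is soluble. Fix a finite Galois extension $E/F$ unramified outside $T$, and put $Z=\Gal(E(\mu)/F)$. For a normal subgroup $N$ of $G$, set
\[
\Gamma_N=G/N\times Z,\qquad\cB_N=\cB(G\times Z,\Gamma_N).
\]
As $Z$ is topologically finitely generated, Lemma \ref{L:pair} shows that $\cB_N$ is finite. It also identifies $\cB_G$ with the kernel of $H^2(G\times Z)\to H^2(Z)$. Let $\Sigma$ be a set of representatives of the non-trivial $F$-conjugacy classes of $G$. Our aim is the following result.

\begin{theorem}\label{T:exist}
Suppose given homomorphisms $\xi_v:\Omega_v\to G$ for $v\in T$, and elements $w_s\in W_s\subseteq G\times Z$ for $s\in\Sigma$, such that
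\[
\sum_{v\in T}\inv_v\xi_v^*b+\sum_{s\in\Sigma}\partial_sb(w_s)=0\qquad\text{for all }b\in\cB_G.
\]
Then there is a surjection $\pi:\Omega\to G$ that is conjugate to $\xi_v$ at each $v\in T$, and whose ramified places outside $T$ are exactly:

(i) one place $v$ for each $s\in\Sigma$, at which $\pi(\sigma_v)$ is conjugate to $s$ and $\phi_v$ agrees with $w_s$ on $E$;

(ii) $15\nu(G)$ further places, all of which split completely in $E$.
\end{theorem}

Here and below, a homomorphism from a subgroup of $\Omega$ to $G/N$ is also regarded as a homomorphism to $\Gamma_N$, by means of the restriction map to $Z$.

\begin{definition}
A \emph{partial solution} $X$ of level $N$ consists of a set $T$ containing the original one, a homomorphism $\rho:\Omega_T\to G/N$ that maps onto $\Gamma_N$, lifts $\xi_v:\Omega_v\to G$ of $\rho$ for $v\in T$, and a set $\Sigma_X\subseteq\Sigma\cap N$ of \emph{pending} elements. Its \emph{obstruction} is the character of $\cB_N$ given by
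\begin{equation}\label{E:obs}
o_X(\omega,\beta)=\sum_{v\in T}\inv_v(\xi_v^*\beta-\alpha)+\sum_{s\in\Sigma_X}\partial_s\beta(w_s),
\end{equation}
where $\alpha$ is any cochain on $\Omega_T$ with $d\alpha=\rho^*\omega$. \qed
\end{definition}

The cochain $\alpha$ exists because $H^3(\Omega_T)=0$, and the reciprocity law shows that its choice does not matter. We may also choose unramified lifts $\xi_v$ at all $v\notin T$ and sum over all places. In that case $\alpha$ may be any cochain on $\Omega$ with $d\alpha=\rho^*\omega$.

We shall use three operations on partial solutions.

(O1) We may enlarge $T$, using unramified lifts at the new places. This does not change $o_X$.

(O2) We may \emph{realise} a pending element $s$. Choose $v\notin T$ such that the image of $\phi_v$ in $\Gamma_N$ is close to that of $w_s$. Define a tame lift $\xi_v$ by sending $\sigma_v$ to $s$ and $\phi_v$ to the $G$-component of $w_s$. Add $v$ to $T$ and remove $s$ from $\Sigma_X$. By Lemma \ref{L:local}(b), this does not change $o_X$.

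(O3) If $v\in T$ and $x\in G/N$ commutes with $\rho(\Omega_v)$, we may conjugate $\xi_v$ by a lift of $x$. The standard homotopy between conjugation and the identity shows that $\xi_v^*\beta$ changes by $\pm\rho^*(\omega/x)$ plus a coboundary. So $o_X$ changes by $\pm\epsilon_{v,x}$, where
\[
\epsilon_{v,x}(\omega,\beta)=\inv_v\rho^*(\omega/x).
\]
Repeating this, we can add to $o_X$ any element of the group generated by the $\epsilon_{v,x}$.

The data of Theorem \ref{T:exist} form a partial solution of level $G$ with zero obstruction. We now set up the inductive step. Let $X$ have level $N$ and $o_X=0$, and let $B=N/N_1$ be a chief factor of $G$, of exponent $p$. Choose $g\in\Sigma\cap(N\smallsetminus N_1)$, with image $\bar g\in B$. Assume that $\Sigma_X=\Sigma\cap N$. We first realise all the pending elements outside $N_1$, except that $g$ is left pending if $B$ is cyclic. We also choose unramified lifts $\xi_v$ for all $v\notin T$.

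Let $\Omega_K$ be the kernel of $\Omega\to\Gamma_N$, and put
\[
\cG=G\times_{G/N}\Omega,\qquad\overline\cG=\cG/N_1.
\]
Then $\cG/N=\Omega$ and $\cG/\Omega_K=G\times Z$. The extension $\overline\cG$ of $\Omega$ by $B$ splits at every place, and so it splits, by Lemma \ref{L:adm}(b). Its sections are the lifts of $\rho$ to $G/N_1$.

Let $\cB'\subseteq\cB_{N_1}$ consist of the classes $(\omega,\beta)$ for which $\omega=d\gamma$ on $\overline\cG$ for some cochain $\gamma$. Each such triple $(\omega,\beta,\gamma)$ gives a cocycle $b=\beta-\gamma$ on $\cG$. For any partial solution of level $N_1$ that lifts $\rho$, we may take $\alpha$ to be the pull-back of $\gamma$. The local terms of its obstruction are then the invariants of $b$. Choose lifts $\tilde w_s\in\cG$ of the $w_s$, and define
\[
\Phi(b)=\sum_v\inv_v\xi_v^*b+\sum_{s\in\Sigma_X}\partial_sb(\tilde w_s).
\]
Note that $\partial_sb(\tilde w_s)=\partial_s\beta(w_s)$ when $s\in N_1$.

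\begin{lemma}\label{L:phi}
There is an element $\phi\in\Omega_K$ such that $\Phi(b)+\partial_gb(\phi)=0$ for every triple $(\omega,\beta,\gamma)$ as above. In particular, this holds for every cocycle $b$ inflated from $\overline\cG$.
\end{lemma}

\begin{proof}
By Pontryagin duality, it is enough to show that $\Phi(b)=0$ whenever $\partial_gb$ vanishes on $\Omega_K$. The commutator pairing of $b$ on $N\times\Omega_K$ is $\cG$-equivariant. It kills $N_1$, because $\Omega_K$ dies in the group on which $\beta$ is defined and $N_1$ dies in the group on which $\gamma$ is defined. If it also kills $g$, then it is zero, as $B$ is simple. Lemma \ref{L:split} then writes the class of $b$ as $\beta_0-\alpha$, where $(d\beta_0,\beta_0)$ is a pair of level $N$. Hence $\Phi(b)=o_X(d\beta_0,\beta_0)=0$.
\end{proof}

Each lift $\rho_1$ of $\rho$ constructed below has $\bar g$ in the image of inertia at a place unramified in $E(\mu)$. Since $B$ is simple, this implies that $\rho_1$ maps onto $\Gamma_{N_1}$.

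\section{Cyclic chief factors}\label{S:cyc}

We keep the notation of Section \ref{S:part}. When $B$ is cyclic, the place that realises $g$ can also be used to solve the embedding problem.

\begin{proposition}\label{P:cyc}
Suppose that $B$ is cyclic. Then $\rho$ lifts to a partial solution of level $N_1$ with pending set $\Sigma\cap N_1$ and zero obstruction. Its local homomorphisms are conjugate to those of $X$ on $T$, and are unramified outside $T$ except at one place $u$, which is as in Theorem \ref{T:exist}(i) for $s=g$.
\end{proposition}

\begin{proof}
Replace $\tilde w_g$ by $\tilde w_g\phi$, with $\phi$ as in Lemma \ref{L:phi}. Then $\Phi=0$. Fix a splitting of $\overline\cG$, enlarge $T$ so that it is unramified outside $T$, and apply Lemma \ref{L:one}. We obtain a lift $\rho_1$ of $\rho$ with one ramified place $u\notin T$, where $\rho_1(\sigma_u)=\bar g$. After conjugating the $\xi_v$ by elements of $N$, we may assume that they lift $\rho_1$ for $v\in T$. This does not affect the invariants of cocycles on $\cG$.

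Let $t$ be the $G$-component of $w_g$. Since $\bar g$ generates the group $B$, we can multiply $\phi_u$ by a power of $\sigma_u$ so that $\rho_1(\phi_u)$ is the image of $t$. Define $\xi_u(\sigma_u)=g$ and $\xi_u(\phi_u)=t$. This gives a partial solution of level $N_1$. By Lemma \ref{L:local}(b), its obstruction on $\cB'$ is given by $\Phi$, and so is zero.

We may twist $\xi_u$ by the Kummer cocycle of a unit of $F_u$, with values in $\langle g^p\rangle\subseteq N_1$. This leaves $\xi_u(\sigma_u)$ unchanged. By Lemma \ref{L:local}(a), it adds to the obstruction an arbitrary multiple of the character $(\omega,\beta)\mapsto\partial_{g^p}\beta(g)$. In view of (O3), it remains to prove that a pair lies in $\cB'$ if it is killed by this character and by all the $\epsilon_{v,x}$ with $v\in T$ and $x\in B^{\Omega_v}$.

If $\partial_{g^p}\beta(g)=0$, then the pair restricts to zero in $\cB(\langle g\rangle,B)$, by Lemma \ref{L:pair}. So $\omega$ is trivial on $B$. Use $\rho_1$ to pull $\omega$ back to $B\rtimes\Omega_T$, where $T$ now contains $u$. As $H^2(B)=H^3(\Omega_T)=0$, the Hochschild--Serre spectral sequence shows that the resulting class is $c\cup\bx$ for some $c\in H^2(\Omega_T,B^\vee)$. Now $\epsilon_{v,x}(\omega,\beta)=\pm\inv_v(c\cup x)$. Local duality therefore shows that $c$ is trivial at every $v\in T$, and it is automatically trivial at the other places. By Lemma \ref{L:adm}(b), $c$ vanishes in $H^2(\Omega,B^\vee)$. Hence $\omega$ is a coboundary on $\overline\cG=B\rtimes\Omega$, as required.
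\end{proof}

\section{Non-cyclic chief factors}\label{S:noncyc}

We continue with the notation of Section \ref{S:part}. A $3$-cocycle $\omega$ on a group containing $B$ determines an equivariant alternating trilinear form on $B$, namely
\[
\omega_\alt(x,y,z)=(\omega/x)(y,z)-(\omega/x)(z,y).
\]
Suppose that $\Omega$ acts on $B$ through a finite quotient $\Delta$, and that $M>1$ is a power of $p$. We map $A=(\bZ/M)[\Delta]$ onto $B$ by sending its standard generator $a$ to $\bar g$.

\begin{lemma}\label{L:van}
Let $\omega$ be a $3$-cocycle on $B\rtimes\Omega$ with $\omega_\alt=0$. Suppose that $\omega/x$ is trivial in $H^2(\Omega_v)$ for all real $v$ and all $x\in B^{\Omega_v}$. Then $\omega$ is a coboundary on $A\rtimes\Omega$ when $M$ and $\Delta$ are large enough.
\end{lemma}

\begin{proof}
We may pass to the limit and work on $P\rtimes\Omega$, where $P=\bZ_p[[\Omega]]$. We have
\[
H^j(P)=\varinjlim_\Delta\Hom\bigl(\textstyle\bigwedge^j\bZ_p[\Delta],\mu\bigr)\qquad(j\ge1).
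\]
In the Hochschild--Serre spectral sequence, $E_2^{3,0}=H^3(\Omega)=0$, and $E_2^{2,1}=0$ because $H^1(P)$ is coinduced. The image of $\omega$ in $E_2^{0,3}$ is given by $\omega_\alt$, and so is zero. It remains to consider its image $\eta$ in $E_2^{1,2}$.

The class $\eta$ comes from $H^1(\Delta,\Hom(\bigwedge^2\bZ[\Delta],\mu_L))$ for some $\Delta=\Gal(L/F)$, where $\mu_L$ is the group of $p$-power roots of unity in $L$. The module $\bigwedge^2\bZ[\Delta]$ is the sum of a free module and of the modules $\Ind_{\langle\tau\rangle}^\Delta\bZ(1\wedge\tau)$, one for each involution $\tau\in\Delta$. By Shapiro's lemma, $\eta$ is determined by components
\[
\eta_\tau\in H^1\bigl(\langle\tau\rangle,\Hom(\bZ(1\wedge\tau),\mu_L)\bigr).
\]
When $\Delta$ is enlarged, the component at a new involution comes from the component at its image, and is zero if that image is trivial. All involutions of $\Omega$ are complex conjugations. So by compactness we can enlarge $\Delta$ until every involution maps to $1$ or to a complex conjugation in the original group. It is therefore enough to show that $\eta_\tau=0$ when $\tau$ is a complex conjugation.

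Such a $\tau$ acts trivially on $\Hom(\bZ(1\wedge\tau),\mu)$, so nothing is lost on replacing $\mu_L$ by $\mu$. Thus it suffices to show that $\omega$ is trivial on $(\bZ\oplus\bZ\tau)\rtimes\langle\tau\rangle$. The cohomology of this group is the equivariant cohomology of the torus $\bR^2/\bZ^2$, on which $\tau$ exchanges the coordinates. The action is free away from the diagonal circle, so the equivariant cohomology relative to that circle vanishes in degree three. Hence restriction to
\[
H^3(\bZ(1+\tau)\times\langle\tau\rangle)\simeq H^2(\langle\tau\rangle)
\]
is injective. It sends $\omega$ to $\omega/x$ with $x=(1+\tau)\bar g$, which is trivial by hypothesis.
\end{proof}

The next lemma is a form of Smith's principle (cf.\ the Introduction of \cite{De}).

\begin{lemma}\label{L:smith}
Let $Q$ be a finite abelian group. For large $m$ there is a function $D:\{1,\dots,m\}^3\to Q$ such that $D(i,j,k)+f_1(i,j)+f_2(i,k)+f_3(j,k)$ has a zero for all $Q$-valued functions $f_1,f_2,f_3$.
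\end{lemma}

\begin{proof}
At most $|Q|^{3m^2}(|Q|-1)^{m^3}$ functions $D$ fail, and this is less than $|Q|^{m^3}$ for large $m$.
\end{proof}

\begin{proposition}\label{P:noncyc}
Suppose that $B$ is not cyclic. Then $\rho$ lifts to a partial solution of level $N_1$ with pending set $\Sigma\cap N_1$ and zero obstruction. Its local homomorphisms are conjugate to those of $X$ on $T$, and are ramified outside $T$ at exactly $15$ places, all of which split completely in $E$.
\end{proposition}

\begin{proof}
There are four steps.

\smallskip
I. \emph{A first lift.} By Lemmas \ref{L:adm}(b) and \ref{L:phi}, we may apply Proposition \ref{P:three} to $\overline\cG$, the element $\bar g$, the element $\phi\in\Omega_K$ and the images of the $\xi_v$. This gives a lift $\rho_1$ of $\rho$ with three new ramified places. Conjugate the $\xi_v$, for $v\in T$, by elements of $N$ so that they lift $\rho_1$. At the new places put
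\begin{equation}\label{E:new}
\xi_{v_1}(\sigma_{v_1})=\xi_{v_2}(\sigma_{v_2})=g,\qquad\xi_{v_3}(\sigma_{v_3})=g^{-1},\qquad\xi_{v_i}(\phi_{v_i})=1.
\end{equation}
These places contribute $(1+1-1)\partial_gb(\phi)$ to the sum of the invariants of $b$. So we obtain a partial solution $Y$ of level $N_1$ whose obstruction vanishes on $\cB'$.

Let $\cO_\infty$ be the group of characters of $\cB_{N_1}$ generated by the $\epsilon_{v,x}$ with $v$ real and $x\in B^{\Omega_v}$. It depends only on the conjugacy classes of the $\xi_v$ at the real places, which will not change. Let $\cO_3$ be the group generated by the characters $\omega_\alt(\bar g,x,x')$ with $x,x'\in B$. Write $\cB''$ for the annihilator of $\cO_3+\cO_\infty$. Since $\bar g$ generates the module $B$, Lemma \ref{L:van} applies to all elements of $\cB''$.

\smallskip
II. \emph{The obstruction on $\cB''$.} Identify $\overline\cG$ with $B\rtimes\Omega$ by means of $\rho_1$. Choose $A=(\bZ/M)[\Delta]$ so that, for all pairs in $\cB''$, we can write $\omega=d\gamma$ on $\Pi=A\rtimes\Omega$. In this step a triple means such a system $(\omega,\beta,\gamma)$. It gives a cocycle $\beta-\gamma$ on $\tilde\cG=G\times_{G/N_1}\Pi$. Put
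\[
\Lambda=\Ker(A\to B),\qquad\Omega^\circ=\Ker(\Omega\to\Gamma_{N_1}\times\Delta),\qquad V=\Lambda\times\Omega^\circ.
\]
Then $V$ and $N\times_BA$ are commuting normal subgroups of $\tilde\cG$. The commutator pairing of $\beta-\gamma$ between them is given by $-(\gamma/x)(w)$, for $w\in V$ and $x\in A$. This expression is therefore bi-additive and equivariant.

Suppose that $z\in Z^1(\Omega,A)$ is produced by Proposition \ref{P:three} from the generator $a$, an element $w\in V$, and cocycles $y_v$ that have values in $\Lambda$ and are almost all zero. We define a new partial solution $Y*z$ as follows. Its global homomorphism is $\bar z\rho_1$, where $\bar z$ is the image of $z$ in $B$. For $v\in T$, choose $(g_v,x_v)\in N\times_BA$ such that $x_v$ conjugates the section $y_v$ into $z|_{\Omega_v}$, and conjugate $\xi_v$ by $g_v$. At the three new places use \eqref{E:new}. We compute the obstruction with $\alpha=z^*\gamma$. Since conjugation in $\tilde\cG$ does not affect the invariants of $\beta-\gamma$, Lemma \ref{L:local}(b) gives
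\begin{equation}\label{E:twist}
o_{Y*z}(\omega,\beta)=o_Y(\omega,\beta)-\sum_v\inv_v(y_v^*\gamma-\gamma|_{\Omega_v})-(\gamma/a)(w)
\end{equation}
for a finite set of triples, chosen in advance, that represents $\cB''$.

We shall find $(y_v)$ and $w$ for which the right-hand side of \eqref{E:twist} vanishes for \emph{all} triples. The triples $(0,0,\gamma)$ then give \eqref{E:three}, so that $z$ exists by Lemma \ref{L:adm}(a) and Proposition \ref{P:three}.

Consider first the triples for which $\gamma/a$ vanishes on $V$. For these, $\gamma/x$ vanishes on $V$ for all $x\in A$. By Lemma \ref{L:pair}, the pair $(\omega,\gamma)\in\cB(\Pi,\overline\cG)$ comes from a class $c\in H^1(\overline\cG,\Lambda^\vee)$ that vanishes on $B\times\Omega^\circ$. So $c$ lies in the finite group $H^1(\Omega/\Omega^\circ,\Lambda^\vee)$, and the term at $v$ in \eqref{E:twist} is $\pm\inv_v(c\cup y_v)$.

Suppose that $c$ is trivial at every place. Its image in $H^2(\Omega,B^\vee)$ is then zero, by Lemma \ref{L:adm}(b), and so $c$ lifts to some $\tilde c\in H^1(\Omega,A^\vee)$. Altering $\gamma$ by $\pm\tilde c\cup\bx$ makes the pair $(\omega,\gamma)$ trivial. Hence $\omega$ is a coboundary on $\overline\cG$, and $o_Y(\omega,\beta)=0$ by Step I. Thus, on the triples under consideration, $o_Y$ factors through the localisations of $c$ at finitely many places. Local duality now gives cocycles $y_v$, almost all zero, for which the first two terms on the right of \eqref{E:twist} cancel on these triples.

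With this choice, the sum of the first two terms is a homomorphism on the group of all triples that factors through $(\gamma/a)|_V$. By Pontryagin duality it is evaluation at some $w\in V$, as required. Replacing $Y$ by $Y*z$, at the cost of three more places, we have $o_Y\in\cO_3+\cO_\infty$.

\smallskip
III. \emph{The cubic part.} Choose $A$, the cochains $\gamma$ and the group $\Omega^\circ$ afresh for the new $Y$. If $\phi$ is a product of commutators in $\Omega^\circ$, then \eqref{E:three} holds with $y_v=0$ and $w=\phi$, because residues are characters. We call the resulting cocycle $z$, together with the choice of the $(g_v,x_v)$, a \emph{block} for $\phi$.

We construct blocks one after another. Each time we enlarge $T$ to contain all the places used so far, and we approximate $\phi$ so closely that the earlier blocks vanish on the three new decomposition groups. A block can then be applied to any twist of $Y$ by earlier blocks. The computation leading to \eqref{E:twist} shows that the obstruction remains zero on $\cB''$.

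Let $Q=(\cO_3+\cO_\infty)/\cO_\infty$, and choose $m$ and $D$ as in Lemma \ref{L:smith}. Construct blocks $z_1,\dots,z_m$ and then $z'_1,\dots,z'_m$, all for $\phi=1$. Blocks $z''_1,\dots,z''_m$, for elements $\phi_1,\dots,\phi_m$, will be chosen below. Put
\[
Y_{ijk}=Y*z_i*z'_j*z''_k\qquad(0\le i,j,k\le m),
\]
where an index $0$ means that the corresponding twist is omitted. We shall prescribe the third difference of the obstructions of the $Y_{ijk}$.

Fix a pair $(\omega,\beta)$ from a finite set representing $\cB_{N_1}$, and fix $i,j\ge1$. Each of $Y_{ij0}$, $Y_{i00}$, $Y_{0j0}$, $Y_{000}$ defines a map $B\rtimes\Omega\to\Gamma_{N_1}$. Let $\omega_{ij}$ be the sum of the four pull-backs of $\omega$, with signs $+,-,-,+$. We claim that $\omega_{ij}=d\gamma_{ij}$ for some cochain $\gamma_{ij}$.

To see this, pull $\omega$ back to $B^3\rtimes\Omega$ by the addition map $B^3\to B$. Apply the projector $\prod_r(1-e_r^*)$, where $e_r$ is the endomorphism that kills the $r$-th factor of $B^3$. By the K\"unneth formula, this projector kills $H^q(B^3)$ for $q<3$, and its image on $H^3(B^3)$ is $\Hom(B^{\otimes3},\mu)$. The Hochschild--Serre spectral sequence then shows that the projected class is $\bx_1\cup\bx_2\cup\bx_3$, formed with respect to some equivariant trilinear form. As $H^3(\Omega)=0$, it follows that $\omega_{ij}$ has class $(\bar z_i\cup\bar z'_j)\cup\bx$. At each place, either one of $\bar z_i$ and $\bar z'_j$ is trivial or both are unramified. So $\bar z_i\cup\bar z'_j$ lies in $\Sha^2(F,B^\vee)=0$, which proves the claim.

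We choose all the $\gamma_{ij}$ before constructing the $z''_k$. Form the fibre product, over $B\rtimes\Omega$, of the four pull-backs of $G\times Z\to\Gamma_{N_1}$. On this group the signed sum of the four copies of $\beta$, minus $\gamma_{ij}$, is a cocycle. For each $k\ge0$, the quantity
\[
(o_{Y_{ijk}}-o_{Y_{i0k}}-o_{Y_{0jk}}+o_{Y_{00k}})(\omega,\beta)
\]
is the sum of the invariants of this cocycle at the local homomorphisms of these four partial solutions. Passing from $0$ to $k$ conjugates all four by the same element $g_v$ at the old places. So only the three places of $z''_k$ contribute to the difference. By Lemma \ref{L:local}(b), the third difference is therefore $-\psi_{ij}(\phi_k)$, where $\psi_{ij}=\gamma_{ij}/\bar g$.

On $\Omega^\circ$ we have $d\psi_{ij}=\omega_{ij}/\bar g$, which is inflated from $B^2$ by the homomorphism $(\bar z_i,\bar z'_j)$. Hence $\psi_{ij}$ is additive on the commutator subgroup of $\Omega^\circ$, and
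\begin{align*}
-\psi_{ij}([w,w'])&=d\psi_{ij}(w,w')-d\psi_{ij}(w',w)\\
&=\omega_\alt(\bar g,\bar z_i(w),\bar z'_j(w'))+\omega_\alt(\bar g,\bar z'_j(w),\bar z_i(w')).
\end{align*}
Inertia at the places of the blocks shows that the first $2m$ blocks together map $\Omega^\circ$ onto $B^{2m}$. Choose $w$ with $\bar z_i(w)=x$ and $w'$ with $\bar z'_j(w')=x'$, all their other coordinates being zero. Then $[w,w']$ contributes $\omega_\alt(\bar g,x,x')$ at the index $(i,j)$, and zero at all other indices. Taking each $\phi_k$ to be a product of such commutators, we can make the third differences equal to any prescribed elements of $\cO_3$.

We choose them to lift $D(i,j,k)$. In $Q$, the obstruction of $Y_{ijk}$ is then $D(i,j,k)$ plus a sum of terms that each involve at most two indices. By Lemma \ref{L:smith}, some $Y_{ijk}$ with $i,j,k\ge1$ has obstruction in $\cO_\infty$. It has nine more ramified places than $Y$.

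\smallskip
IV. \emph{The real places.} Operation (O3) at the real places now makes the obstruction zero. We have introduced $3+3+9$ ramified places. Their Frobenius elements approximate elements that are trivial in $Z$, and so these places split completely in $E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:exist}]
Apply Propositions \ref{P:cyc} and \ref{P:noncyc} along a chief series of $G$. The result is a partial solution of level $1$, whose local homomorphisms are the restrictions of a surjection $\pi:\Omega\to G$. Each $s\in\Sigma$ has been realised once, and each non-cyclic chief factor has added $15$ ramified places.
\end{proof}

\section{Resolvends and local invariants}\label{S:loc}

In this section $G$ is any finite group. We shall evaluate characters of $\Cl(O_FG)$ on rings of integers and compare the answer with Lemma \ref{L:local}. We write $O_v$ for the ring of integers of $F_v$, with $O_v=F_v$ when $v$ is infinite.

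By means of resolvends \cite[\S2]{AM}, we identify $F_\pi$ with the left $FG$-module of those $r\in F^cG$ for which $w(r)=r\pi(w)$ for all $w\in\Omega$. Its generators are the invertible such $r$, and $O_\pi$ consists of those with integral coefficients. The same applies locally.

Let $\bT$ be the $F$-torus of units of the centre of $FG$, and let $\Det$ be the reduced norm. This embeds $G^{ab}$ in $\bT$, and we put $\bT'=\bT/G^{ab}$. Fr\"ohlich's description of the class group \cite[Chapter I]{Fr} is
\[
\Cl(O_FG)=\bT(\bA_F)/\bT(F)U,\qquad U=\prod_v\Det(O_vG)^\times.
\]
Let $\cC$ be the group of continuous characters $\lambda=\sum_v\lambda_v$ of $\bT'(\bA_F)/\bT'(F)$ that have finite order and kill the image of $U$. We take their values in $\bQ/\bZ$.

\begin{lemma}\label{L:char}
Every character of $\Cl(O_FG)$ is induced by an element of $\cC$.
\end{lemma}

\begin{proof}
The map $\bT(\bA_F)/\bT(F)\to\bT'(\bA_F)/\bT'(F)$ comes from an isogeny of tori. So it is proper, and its cokernel is killed by $|G|$. As $\Sha^1(F,G^{ab})=0$, its kernel is the image of $\prod_vG^{ab}\subseteq U$. A character of $\Cl(O_FG)$ therefore descends to the closed image and extends to a character of finite order.
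\end{proof}

It costs nothing to treat other ambiguous ideals along with $O_\pi$. Fix a function $j:\bZ_{>0}\to\bZ$ with $j(1)=0$; rings of integers correspond to $j=0$. If $v$ is finite and $\xi:\Omega_v\to G$ is tame with ramification index $e$, let $\cL_\xi$ be the $j(e)$-th power of the radical of $O_\xi$. If $v$ is infinite, every $\xi$ counts as tame and $\cL_\xi$ is the whole algebra.

For $s\in G$ of order $e$, put
\[
\varepsilon_i=\frac1e\sum_{k=0}^{e-1}\zeta_e^{ik}s^{-k},\qquad r_s(y)=\sum_{i=j(e)}^{j(e)+e-1}y^i\varepsilon_i.
\]
The map $r_s$ is multiplicative and $r_s(\zeta_e)=s$. So $\Theta_s(y)=\Det r_s(y^{1/e})$ is a cocharacter of $\bT'$. Take $W_s$ inside $G\times\Omega$, and let $F_s$ be the fixed field of its image in $\Omega$. For $(t,w)\in W_s$ we have $w(\varepsilon_i)=t^{-1}\varepsilon_it$, and so $\Theta_s$ is defined over $F_s$.

A tame $\xi$ at a finite place has \emph{type} $(s,t)$ if $\xi(\sigma_v)=s$ and $\xi(\phi_v)=t$. We choose a uniformiser $\varpi$ with a root $\varpi^{1/e}$ fixed by $\phi_v$. Let $\xi_t$ be the unramified homomorphism of type $(1,t)$. Its ring of integers has a generator $u_t\in(O_v^{nr}G)^\times$, by \cite[\S3]{AM}. At an infinite place, we let $s$ be the generator of $\xi(\Omega_v)$, and we put $t=1$, $u_t=1$ and $\varpi=-1$.

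Part (a) of the next lemma is the Stickelberger factorisation of \cite[\S7]{AM}. Part (b) is in the spirit of Taylor's fixed point theorem \cite{Ta}, but it needs no hypothesis on the ramification of $F/\bQ$.

\begin{lemma}\label{L:fac}
(a) If $\xi$ has type $(s,t)$, then $r_\xi=u_t\,r_s(\varpi^{1/e})$ generates $\cL_\xi$ over $O_vG$.

(b) If $v$ is finite and $t,t'\in G$, then $\Det(u_{tt'}u_{t'}^{-1}u_t^{-1})\in\Det(O_vG)^\times$.
\end{lemma}

\begin{proof}
(a) This is clear at infinite places. At a finite place, $\sigma_v$ multiplies $r_s(\varpi^{1/e})$ by $s$, and $\phi_v$ sends it to $t^{-1}r_s(\varpi^{1/e})t$. So $r_\xi$ lies in the algebra defined by $\xi$. We may check that it generates $\cL_\xi$ after tensoring with $O_v^{nr}$. The lattice then consists of the sums $\sum_{i=j(e)}^{j(e)+e-1}\varpi^{i/e}x_i$ with $x_i\in O_v^{nr}G$ and $x_is=\zeta_e^ix_i$. This is $O_v^{nr}G\,r_s(\varpi^{1/e})$.

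(b) Write $u=u_{tt'}u_{t'}^{-1}u_t^{-1}$. By Greenberg's construction, $(O_v^{nr}G/\varpi^k)^\times$ is the group of geometric points of a connected linear algebraic group $H$ over the residue field, whose rational points are $(O_vG/\varpi^k)^\times$. The image of $u$ in $H/[H,H]$ is fixed by Frobenius. As $[H,H]$ is connected, Lang's theorem writes $u$, modulo $\varpi^k$, as a rational point times a product of commutators. Hence
\[
\Det u\in\Det(O_vG)^\times\cdot\Det(1+\varpi^kO_v^{nr}G)
\]
for every $k$. The result follows because $\Det(O_vG)^\times$ is compact.
\end{proof}

\begin{definition}
Let $\Br$ be the kernel of $H^2(G\times\Omega)\to H^2(\Omega)$, and put $\cX=\cC\times\Br$. For $x=(\lambda,b)\in\cX$ and tame $\xi:\Omega_v\to G$, set
\begin{equation}\label{E:xv}
x_v(\xi)=\lambda_v(\Det r_\xi)+\inv_v(\xi,\mathrm{id})^*b.
\end{equation}
Here $\Det r_\xi$ is viewed in $\bT'(F_v)$. The value does not depend on the generator $r_\xi$, and is unchanged if $\xi$ is conjugated.

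Let $\lambda_s$ be the character of $\Omega_{F_s}$ that corresponds to the idele class character $\lambda\circ N_{F_s/F}\circ\Theta_s$. Define a character of $W_s$ by
\[
\theta_s(x)=\lambda_s+\partial_sb.
\]
We write $\cX_0$ for the group of those $x$ with $\theta_s(x)=0$ for all $s\in G$. \qed
\end{definition}

Conjugation by $(t,w)\in G\times\Omega$ carries $\theta_s(x)$ to $\theta_{s'}(x)$, where $s'=ts^{1/\kappa(w)}t^{-1}$. So in the definition of $\cX_0$ it is enough to let $s$ run over $\Sigma$.

\begin{proposition}\label{P:loc}
Let $x\in\cX$. Put $\delta_v(x)(t)=x_v(\xi_t)$ for finite $v$, and $\delta_v(x)=0$ for infinite $v$.

(a) Each $\delta_v(x):G\to\bQ/\bZ$ is a homomorphism, and almost all of them are zero.

(b) If $\xi$ has type $(s,t)$, and $f_0=(\xi_t,\mathrm{id}):\Omega_v\to W_s$, then
\[
x_v(\xi)=\delta_v(x)(t)+\theta_s(x)(f_0(\rec_v\varpi)).
\]
\end{proposition}

\begin{proof}
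(a) The contribution of $\lambda$ is a homomorphism by Lemma \ref{L:fac}(b). By Hilbert's Theorem 90, the image of $b$ in $H^2(G\times\Omega,F^{c\times})$ comes from $H^2(G,F^\times)$. The valuation at $v$ maps this group to $H^2(G,\bZ)=\Hom(G,\bQ/\bZ)$, and up to sign the resulting character is the contribution of $b$. Both contributions vanish at almost all places, by the continuity of $\lambda$ and Lemma \ref{L:local}(b).

(b) By Lemma \ref{L:fac}(a), $\Det r_\xi=\Det(u_t)\Theta_s(\varpi)$. Since $\Omega_v\subseteq\Omega_{F_s}$, we have $\lambda_v(\Theta_s(\varpi))=\lambda_s(\rec_v\varpi)$. The corresponding formula for $b$ is Lemma \ref{L:local}(a).
\end{proof}

\section{Soluble groups}\label{S:sol}

We now prove a result that contains both Theorem \ref{T:A} and Theorem \ref{T:C}.

\begin{definition}
A \emph{local datum} $\eta$ consists of a finite set $S$ of places and, for each $v\in S$, an arbitrary homomorphism $\eta_v:\Omega_v\to G$ together with a full, free $O_vG$-lattice in the corresponding algebra. We define $x_v(\eta_v)$ by \eqref{E:xv}, using a generator of this lattice.

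We say that $\pi:\Omega\to G$ \emph{matches} $\eta$ if it is conjugate to $\eta_v$ at each $v\in S$ and is tame elsewhere. Then $F_\pi$ contains a locally free lattice $\cL_\pi$ whose completions are the given lattices on $S$, transported by isomorphisms of Galois algebras, and the lattices of Section \ref{S:loc} elsewhere. We write $\cR_\eta$ for the set of the classes $(\cL_\pi)$. \qed
\end{definition}

Let $r$ generate $F_\pi$, and let $r_v$ generate the completion of $\cL_\pi$ at $v$. Then $(\cL_\pi)$ is represented by $(\Det r_v/\Det r)_v$, and the image of $\Det r$ lies in $\bT'(F)$. Together with the reciprocity law for the Brauer group, this gives
\begin{equation}\label{E:global}
\lambda((\cL_\pi))=\sum_{v\in S}x_v(\eta_v)+\sum_{v\notin S}x_v(\pi|_{\Omega_v})\qquad\text{for all }x=(\lambda,b)\in\cX.
\end{equation}

\begin{proposition}\label{P:real}
Let $G$ be soluble and let $\cC_1$ be a finite subgroup of $\cC$. There is a finite subgroup $\Br_1$ of $\Br$ with the following property. Suppose that $t_v\in G$ (for $v\notin S$) and $w_s\in W_s$ (for $s\in\Sigma$) are such that the character
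\[
\Psi(x)=\sum_{v\in S}x_v(\eta_v)+\sum_{v\notin S}\delta_v(x)(t_v)+\sum_{s\in\Sigma}\theta_s(x)(w_s)
\]
of $\cX$ vanishes on $\Br_1$. Then there is a surjection $\pi$ matching $\eta$ with $\lambda((\cL_\pi))=\Psi(\lambda,0)$ for all $\lambda\in\cC_1$. It has exactly $k_F(G)+15\nu(G)$ ramified places outside $S$, and these may be chosen outside any given finite set.
\end{proposition}

\begin{proof}
Choose a finite Galois extension $E/F$ containing $\mu_{|G|}$ such that $\lambda_s$ kills $\Omega_E$ for all $\lambda\in\cC_1$ and $s\in G$. Let $\Br_1$ be the image of the group $\cB_G$ attached to $E$. Choose $T$ to contain $S$, the given finite set, the places ramified in $E$, and the places at which $\delta_v$ is non-zero on $\cC_1\times\Br_1$. Put $\xi_v=\eta_v$ on $S$. On $T\smallsetminus S$, let $\xi_v$ be $\xi_{t_v}$ at the finite places and trivial at the infinite ones.

The vanishing of $\Psi$ on $\Br_1$ is the hypothesis of Theorem \ref{T:exist}. Let $\pi$ be the surjection that it provides, and apply \eqref{E:global} with $x=(\lambda,0)$. The places in $T$ contribute the first two sums in $\Psi(x)$. By Proposition \ref{P:loc}, the place attached to $s\in\Sigma$ contributes $\lambda_s(w_s)$. The remaining places contribute nothing, since each of them is unramified in $F_\pi$ or split in $E$.
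\end{proof}

\begin{theorem}\label{T:crit}
Let $G$ be any finite group. If $c\in\cR_\eta$, then there are elements $t_v\in G$, for $v\notin S$, such that
\begin{equation}\label{E:crit}
\lambda(c)=\sum_{v\in S}x_v(\eta_v)+\sum_{v\notin S}\delta_v(x)(t_v)\qquad\text{for all }x=(\lambda,b)\in\cX_0.
\end{equation}
Conversely, suppose that $G\ne1$ is soluble and that $c\in\Cl(O_FG)$ satisfies this condition. Then $c=(\cL_\pi)$ for infinitely many surjections $\pi$ that match $\eta$ and have exactly $k_F(G)+15\nu(G)$ ramified places outside $S$. These places may be chosen outside any given finite set.
\end{theorem}

\begin{proof}
The first assertion follows from \eqref{E:global} and Proposition \ref{P:loc}.

For the converse, use Lemma \ref{L:char} to choose a finite group $\cC_1$ that induces all the characters of $\Cl(O_FG)$, and let $\Br_1$ be as in Proposition \ref{P:real}. The difference of the two sides of \eqref{E:crit} is a character of the finite group $\cC_1\times\Br_1$. It vanishes on the common kernel of the maps $\theta_s$ with $s\in\Sigma$. It is therefore equal to $\sum_s\theta_s(x)(w_s)$ for some $w_s\in W_s$. With these choices, $\Psi(\lambda,b)=\lambda(c)$ on $\cC_1\times\Br_1$. Proposition \ref{P:real} now gives $\pi$ with $(\cL_\pi)=c$. We obtain infinitely many fields by avoiding, at each stage, the places outside $S$ that ramify in the fields already found.
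\end{proof}

Let $\cR_S^*$ be the set of classes that satisfy \eqref{E:crit}, for some $(t_v)$, with the first sum omitted. By Proposition \ref{P:loc}(a), this is a \emph{subgroup} of $\Cl(O_FG)$. Theorem \ref{T:crit} shows that, for soluble $G$, the set $\cR_\eta$ is either empty or a coset of $\cR_S^*$.

\begin{proof}[Proof of Theorem \ref{T:A}]
Take $j=0$ and $S=\emptyset$ in Theorem \ref{T:crit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:C}]
Take $j=0$. If each $\eta_v$ is trivial and its lattice is the ring of integers, then $x_v(\eta_v)=0$. Hence $\cR_S(O_FG)=\cR_S^*$, which is a group.

Now let $\eta$ consist of the restrictions of $\pi_0$, with any choice of lattices. Then $\cR_\eta=(\cL_{\pi_0})+\cR_S^*$. Both parts of the theorem follow from Theorem \ref{T:crit} once we show that $O_\pi\oplus O_FG\simeq O_{\pi_0}\oplus P$ whenever $\pi$ matches $\eta$ and $(P)=(\cL_\pi)-(\cL_{\pi_0})$.

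Identify both $F_{\pi_0}$ and $F_\pi$ with $FG$. For each finite $v$, choose an isomorphism between the completions of $O_{\pi_0}$ and $O_\pi$; for $v\in S$, use the isomorphism of Galois algebras that matches the chosen lattices. These maps are right multiplication by the components of a finite idele $u$ of $FG$, and we have $O_\pi=O_{\pi_0}u$ and $\cL_\pi=\cL_{\pi_0}u$. As $(P)$ is the class of $\Det u$, we can write $P\simeq O_FG\,u'$ with $\Det u'=\Det u$. The two modules in question are obtained from $O_{\pi_0}\oplus O_FG$ by the matrices $\mathrm{diag}(u,1)$ and $\mathrm{diag}(1,u')$, which have the same reduced norm. The modules are therefore isomorphic, by strong approximation for $\mathrm{SL}_2(FG)$.
\end{proof}

\begin{remark}\label{R:sqrt}
Let $G$ have odd order, so that it is soluble by the Feit--Thompson theorem, and take $j(e)=(1-e)/2$ for odd $e$. With $S=\emptyset$, the lattice $\cL_\pi$ is the square root of the inverse different. So Theorem \ref{T:A} holds for the classes of these ideals, over every number field. For abelian $G$, the fact that they form a group is due to Tsang \cite{Ts}. The square root is also locally free at weakly ramified places \cite{Er}, and so Theorem \ref{T:crit} describes its classes in weakly ramified extensions as well. \qed
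\end{remark}

\section{Arbitrary finite groups}\label{S:arb}

In this final section $G$ is any finite group, $j=0$ and $S=\emptyset$. The following result implies Theorem \ref{T:D}.

\begin{theorem}\label{T:gen}
The subgroup of $\Cl(O_FG)$ generated by $\cR(O_FG)$ is equal both to $\cR^*_\emptyset$ and to $\sum_H\Ind_H^G\cR(O_FH)$, where $H$ runs over the Sylow subgroups and the metacyclic subgroups of $G$.
\end{theorem}

\begin{proof}
We have $\Ind_H^G\cR(O_FH)\subseteq\cR(O_FG)\subseteq\cR^*_\emptyset$. By Lemma \ref{L:char}, it is enough to show that if $\lambda\in\cC$ kills all these induced classes, then it kills $\cR_\emptyset^*$. We use the same integer $n$ for all subgroups of $G$.

Call $x\in\cX$ \emph{null} if $x_v(\xi)=0$ for all $v$ and all tame $\xi$. By Proposition \ref{P:loc} and Chebotarev's theorem, this means that all the $\delta_v(x)$ and all the $\theta_s(x)$ vanish. If $(0,b)$ is null, the proof of Proposition \ref{P:loc} shows that $b$ also has invariant zero at the tame homomorphisms defined over finite extensions of the $F_v$. Local corestriction preserves invariants. So the double coset formula shows that corestriction from a subgroup takes null elements of $\Br$ to null elements.

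Let $H$ be a Sylow or metacyclic subgroup. The natural map between the tori attached to $H$ and to $G$ pulls $\lambda$ back to a character $\lambda_H$ with the same local terms. Apply Proposition \ref{P:real} to $H$ with $\cC_1=\langle\lambda_H\rangle$. The characters $\Psi$ form a group, and by our hypothesis each one that kills $\Br_1$ also kills $\lambda_H$. By duality in the finite group $\cC_1\times\Br_1$, there is $b_H\in\Br_1$ such that $(\lambda_H,b_H)$ is killed by every $\Psi$. In other words, $(\lambda_H,b_H)$ is null.

Let $P$ be a Sylow subgroup, and put $b=\cores_P^Gb_P$. For metacyclic $H$ we have
\[
[G:P]\,b_H-b|_H=\sum_{t\in H\backslash G/P}\cores_{H\cap tPt^{-1}}^H(b_H-{}^tb_P).
\]
Each difference on the right is null on $H\cap tPt^{-1}$, and so the left-hand side is null. Every tame local homomorphism has metacyclic image. Hence $([G:P]\lambda,b)$ is null, and $[G:P]\lambda$ kills $\cR^*_\emptyset$. The indices $[G:P]$ have no common factor, so the same is true of $\lambda$.
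\end{proof}

\begin{proof}[Proof of Proposition \ref{P:B}]
Let $C_0=1,C_1,\dots,C_k$ represent the conjugacy classes of cyclic subgroups of $G$, so that $k=k_\bQ(G)$. For tame $\pi$ and $1\le j\le k$, let $\mathfrak r_j(\pi)$ be the product of the primes whose inertia group is conjugate to $C_j$. The discriminant of $O_\pi^{C_i}$ is
\[
\prod_j\mathfrak r_j(\pi)^{m_{ij}},\qquad m_{ij}=|C_0\backslash G/C_i|-|C_j\backslash G/C_i|.
\]
Its ideal class is the square of the Steinitz class of $O_\pi^{C_i}$. It is therefore the image of $(O_\pi)$ under a homomorphism $\Cl(O_FG)\to\Cl(O_F)$.

The numbers $|C_j\backslash G/C_i|$ form the Gram matrix of the linearly independent characters $\Ind_{C_i}^G1$. So $(m_{ij})$ has rank $k$. Suppose that $l>|G|$ is large enough for this to remain true modulo $l$. Then there are homomorphisms $f_j:\Cl(O_FG)\to\Cl(O_F)/l$ such that $f_j((O_\pi))$ is the class of $\mathfrak r_j(\pi)$ for every tame $\pi$.

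Fix $j\ge1$, and let $\Omega$ act trivially on $C_j$. The classes in $H^1(\Omega_T,C_j^\vee)$ are split by a Galois extension $L/F$ that contains $\mu_{|G|}$ and has degree prime to $l$. As $l\mid h_F$, some $w\in\Omega_L$ has non-zero image in $\Cl(O_F)/l$. Apply Lemma \ref{L:one} to this $w$, with all $y_v=0$ and with $s$ a generator of $C_j$. We obtain a tame homomorphism $\pi_j:\Omega\to C_j\subseteq G$ that is totally ramified at one prime, whose class is non-zero modulo $l$, and is unramified elsewhere.

The class $c=\sum_j(O_{\pi_j})$ has $f_j(c)\ne0$ for every $j$. So if $(O_\pi)=c$, then every $C_j$ is conjugate to an inertia group of $\pi$. Thus at least $k$ primes ramify. Moreover the image of $\pi$ meets every conjugacy class of $G$, and so it is the whole of $G$, by Jordan's lemma.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} A. Agboola, L. R. McCulloh, \emph{On the relative Galois module structure of rings of integers in tame extensions}, Algebra Number Theory \textbf{12} (2018), 1823--1886; arXiv:1410.4829.

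\bibitem{AMc} A. Agboola, L. R. McCulloh, \emph{Correction to `On the relative Galois module structure of rings of integers in tame extensions'}, \url{https://web.math.ucsb.edu/~agboola/papers/omnibus.pdf}.

\bibitem{BGS} N. P. Byott, C. Greither, B. Soda\"{\i}gui, \emph{Classes r\'ealisables d'extensions non ab\'eliennes}, J. Reine Angew. Math. \textbf{601} (2006), 1--27.

\bibitem{BS} N. P. Byott, B. Soda\"{\i}gui, \emph{Realizable Galois module classes over the group ring for non abelian extensions}, Ann. Inst. Fourier \textbf{63} (2013), 303--371.

\bibitem{De} J. L. Demeio, \emph{Solvable descent and the Grunwald problem for solvable groups}, arXiv:2604.18099.

\bibitem{Er} B. Erez, \emph{The Galois structure of the square root of the inverse different}, Math. Z. \textbf{208} (1991), 239--255.

\bibitem{Fr} A. Fr\"ohlich, \emph{Galois module structure of algebraic integers}, Springer, 1983.

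\bibitem{HW} Y. Harpaz, O. Wittenberg, \emph{Z\'ero-cycles sur les espaces homog\`enes et probl\`eme de Galois inverse}, J. Amer. Math. Soc. \textbf{33} (2020), 775--805.

\bibitem{Ki} M. Kim, \emph{Arithmetic Chern--Simons theory I}, arXiv:1510.05818.

\bibitem{LS} D. Loughran, T. Santens, \emph{Malle's conjecture and Brauer groups of stacks}, arXiv:2412.04196.

\bibitem{Mc} L. R. McCulloh, \emph{Galois module structure of abelian extensions}, J. Reine Angew. Math. \textbf{375/376} (1987), 259--306.

\bibitem{Ne} J. Neukirch, \emph{On solvable number fields}, Invent. Math. \textbf{53} (1979), 135--164.

\bibitem{NSW} J. Neukirch, A. Schmidt, K. Wingberg, \emph{Cohomology of number fields}, second edition, Springer, 2008.

\bibitem{Ra} D. Rabayev, \emph{Upper bound on the number of ramified primes for odd order solvable groups}, arXiv:1611.04103.

\bibitem{Sc} P. Schmid, \emph{Realizing $2$-groups as Galois groups following Shafarevich and Serre}, Algebra Number Theory \textbf{12} (2018), 2387--2401.

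\bibitem{Se} J.-P. Serre, \emph{Topics in Galois theory}, Jones and Bartlett, 1992.

\bibitem{Sm} A. Smith, \emph{$2^\infty$-Selmer groups, $2^\infty$-class groups, and Goldfeld's conjecture}, arXiv:1702.02325.

\bibitem{Ta} M. J. Taylor, \emph{Classgroups of group rings}, Cambridge University Press, 1984.

\bibitem{Ts} C. Tsang, \emph{On the Galois module structure of the square root of the inverse different in abelian extensions}, J. Number Theory \textbf{160} (2016), 759--804.

\end{thebibliography}

\end{document}
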